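\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newenvironment{proof}[1][Proof]{\medskip\noindent{\it #1:\/} }{\hfill\rule{1.1ex}{1.1ex}\medbreak}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\cB}{\mathcal B}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cL}{\mathcal L}
\newcommand{\ii}{\mathrm i}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\sinc}{sinc}
\DeclareMathOperator{\Si}{Si}
\DeclareMathOperator{\Qdet}{Qdet}
\DeclareMathOperator{\re}{Re}

\title{An exact formula for the real symmetric Pearcey process,\\ and a proof that it is not Pfaffian}
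\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let a real symmetric matrix perform a Brownian bridge from zero to a target with two large eigenspaces and finitely many further eigenvalues (inliers). The eigenvalue paths split into two groups at a cusp. In the absence of inliers, the point process seen at the cusp is the third universal local law of real symmetric random matrices, next to those of the bulk and of the edge. No formula for it was known. We compute all its correlation functions, with arbitrary inliers, in terms of a quartic integral over one real symmetric and one quaternion Hermitian matrix.

As an application, we show that this process is not Pfaffian, for any value of the parameters and on any interval. More generally, its correlation functions cannot be assembled from finitely many two-point kernels in the way determinants and Pfaffians are. This answers a question of Cipolloni, Erd\H os, Kr\"uger and Schr\"oder.
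\end{abstract}

\tableofcontents

\section{Introduction}

Consider a Brownian bridge in the space of $N\times N$ self-adjoint matrices, $N=2n+r$, which starts at $0$. Let its target have two opposite eigenvalues of multiplicity $n$, and $r$ eigenvalues in between, the {\em inliers}. The eigenvalues trace out $N$ non-intersecting paths. For large $n$ they fill one interval at first and two intervals later, and the transition takes place at a cusp. At a fixed time the bridge is a Gaussian matrix with an external source. In the scale of the cusp it reads
\begin{equation}\label{model}
M_n=\ep^{-1}A+\ep^{-1/2}W,\qquad
A=\diag(\overbrace{a,\dots,a}^{n},\overbrace{-a,\dots,-a}^{n},-u_1,\dots,-u_r),
\end{equation}
where $W$ is a standard Gaussian matrix and
$$
a=(2n)^{1/4},\qquad \ep^{-1}=a^2+\tau_n,\qquad \tau_n\to\tau .
$$
The rescaled time $\tau$ and the positions $u_1,\dots,u_r$ are fixed real numbers.

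For complex Hermitian matrices the paths are non-intersecting Brownian motions, and the limit $n\to\infty$ is well understood. For $r=0$ it is the determinantal Pearcey process of Br\'ezin--Hikami \cite{BH98} and Tracy--Widom \cite{TW06}; see also \cite{BK}. Adler, Del\'epine, van Moerbeke and Vanhaecke \cite{ADvMV} introduced the inliers, computed the resulting kernel and found a PDE for the gap probabilities; see also \cite{ACvM}. All of this rests on the Karlin--McGregor formula, or equivalently on the Harish-Chandra--Itzykson--Zuber integral.

This paper is about the {\em real symmetric} case, where these tools are not available. From now on $W$ is a GOE matrix, with density proportional to $e^{-\tr W^2/4}$. The model matters well beyond the Gaussian setting. The density of states of a Wigner-type matrix can vanish only like a square root, at an edge, or like a cube root, at a cusp \cite{AEK}. The statistics at a cusp are universal. This was proved by Erd\H os, Kr\"uger and Schr\"oder \cite{EKrS} in the Hermitian case, by Cipolloni, Erd\H os, Kr\"uger and Schr\"oder \cite{CEKS} in the real case, and by Erd\H os, Henheik and Riabov \cite{EHR} for correlated entries.

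Bulk, edge and cusp in the two symmetry classes thus give six universal laws. Five of them are explicit: the Hermitian ones are determinantal, and the real bulk and edge laws are Pfaffian \cite{Dyson,TW96}. The correlation functions $p^{\rm GOE}_{k,\alpha}$ of the sixth were constructed in \cite{CEKS} as distributions, by a limiting procedure. The remark following the main theorem there points out that no explicit expression is known, that they might fail to be functions, and that it is open whether they are Pfaffian. We settle these three points.

\medskip
The following {\bf notation} is used throughout.

(i) We put
$$
V(z):=\frac{z^4}4-\frac{\tau z^2}2,\qquad U:=\diag(u_1,\dots,u_r),\qquad \Delta(x):=\prod_{i<j}(x_j-x_i).
$$
For $J\subset[k]:=\{1,\dots,k\}$, the tuple $x_J$ lists the $x_j$, $j\in J$, by increasing index.

(ii) $\cB_k$ is the affine space of real symmetric matrices $B$ of size $k+r$ whose lower right $r\times r$ corner is $U$. The eigenvalues of $B$ are $b_1,\dots,b_{k+r}$. Next, $\cY_k$ is the space of quaternion Hermitian $k\times k$ matrices $Y$, of real dimension $k(2k-1)$. The eigenvalues of $Y$ are $y_1,\dots,y_k$, and $\tr f(Y)=\sum_jf(y_j)$. The Lebesgue measures are normalized by
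$$
\int_{\cB_k}e^{-\frac14(\tr B^2-\tr U^2)}dB=1,\qquad\int_{\cY_k}e^{-\frac12\tr Y^2}dY=1 .
$$

(iii) The two matrices are coupled by
$$
P(B,Y):=\prod_{l=1}^{k+r}\prod_{j=1}^k(b_l-\ii y_j).
$$
Like $\tr Y^m$ and $\Qdet Y:=\prod_jy_j$, this is a polynomial in the real coordinates of the matrices. Such polynomials are extended to complex values of the coordinates.

\medskip
For even $k\geq2$ define the entire antisymmetric function
\begin{multline}\label{Psi}
\Psi_k(x):=\frac{e^{\frac12\tr V(U)}\,\Delta(x)}{(8\pi e^{\tau^2/2})^{k/2}}
\int_{\cB_k}\int_{\cY_k}P(B,Y)\\
\times\exp\Big(-\tfrac12\tr V(B)-\tr V(\ii Y)+\sum_{j=1}^kx_j\big(\tfrac12B_{jj}+\ii Y_{jj}\big)\Big)\,dY\,dB .
\end{multline}
For $p\geq0$ and a tuple $x'$ of even length $q$, set
\begin{multline}\label{Phi}
\Phi(x_1,\dots,x_p\,;x'):=2^p\int_{-\infty}^{x_1}dw_1\int_{x_1}^{x_2}dw_2\cdots\int_{x_{p-1}}^{x_p}dw_p\\
\times\Psi_{2p+q}(w_1,x_1,\dots,w_p,x_p,x').
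\end{multline}
The first integral is oscillatory, and $\int_{-\infty}^0f$ stands for $\lim_{\eta\downarrow0}\int_{-\infty}^0e^{\eta w}f(w)dw$. Proposition \ref{prop:abel} evaluates this limit as an absolutely convergent integral.

\begin{theorem}\label{thm:formula}
The eigenvalues of $M_n$ converge in law, for the vague topology, to a simple point process on $\R$, the {\em real Pearcey process with inliers}. The correlation measures converge vaguely as well. For $x_1<\dots<x_k$, the $k$-point correlation function of the limit is
\begin{equation}\label{rho}
\rho_k(x_1,\dots,x_k)=\sum_{\substack{J\subset[k]\\ k-|J|\ {\rm even}}}\Phi(x_J\,;x_{[k]\setminus J}).
\end{equation}
The right-hand side is an entire function on $\C^k$.
\end{theorem}

For instance, the density is $\rho_1(x)=2\int_{-\infty}^x\Psi_2(w,x)dw$; it is written out in Section \ref{sec:examples}.

\medskip\noindent{\bf Absence of a kernel}: A point process is {\em Pfaffian} if $\rho_k(x)={\rm Pf}\,[K(x_i,x_j)]_{i,j\leq k}$ for all $k$, with an antisymmetric $2\times2$ matrix kernel $K$. We shall exclude a much wider class. Say that a process is {\em of kernel type} on an open interval $E$ if there are an integer $\nu$ and functions $K_1,\dots,K_\nu:E^2\to\C$ with the following property. For each $k$, almost everywhere on $\{x\in E^k:x_1<\dots<x_k\}$, the function $\rho_k$ is a linear combination of products of factors $K_l(x_i,x_j)$, and in each product each variable occurs in at most $\nu$ factors. No regularity of the $K_l$ is required. Determinantal, permanental and Pfaffian processes are of kernel type, with matrix kernels of any fixed size. So are finite mixtures and finite independent superpositions of them.

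\begin{theorem}\label{thm:nonpf}
For all $\tau$, $r$ and $u_1,\dots,u_r$, there is no non-empty open interval on which the real Pearcey process with inliers is of kernel type. In particular, it is not Pfaffian.
\end{theorem}

\begin{corollary}\label{cor:univ}
The universal cusp correlation functions $p^{\rm GOE}_{k,\alpha}$ of real symmetric random matrices are given by (\ref{rho}), with $r=0$ and $\tau=\alpha$. They are real analytic functions off the diagonals, and there is no $\alpha$ for which they are Pfaffian.
\end{corollary}

Both theorems concern a single time; we do not treat the joint law at several times. Their proofs do not use the universality results.

\medskip
The method is as follows. Inliers enter even when $r=0$. If $k$ eigenvalues are pinned, the others form a reweighted mixture of models (\ref{model}) with $k$ more inliers, and these inliers are the eigenvalues of $B$. The weight is the absolute value of a product of characteristic polynomials. Attaching a sign to each $k$-tuple of eigenvalues removes the absolute value. We borrow this device of {\em spin variables} from the work of Tribe and Zaboronski \cite{TZ14,TZ23} on the real Ginibre ensemble, which builds on \cite{EKS}. The duality of Br\'ezin--Hikami \cite{BH01} and Desrosiers \cite{Des} then produces the matrix $Y$. In this way $\Psi_k$ appears as a signed correlation function.

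Signed correlations alone do not obviously determine the process, because the spin at $-\infty$ is lost in the limit. We prove that it averages to zero, using the exact value of the constant in (\ref{Psi}). Formula (\ref{rho}) then follows from an identity in the spirit of de Bruijn \cite{dB}.

Theorem \ref{thm:nonpf} comes from counting dimensions. For a process of kernel type, the functions $t\mapsto\rho_{|I|+1}(t,x_I)$, $I\subset[m]$, span a space of dimension polynomial in $m$. Analytic continuation transfers this bound to $\Psi$. The asymptotics of $\Psi$ in a complex direction contain $m$ independent square roots, which force the dimension to be exponential.

\section{Pinned eigenvalues and a pair of coupled matrices}

Let $\xi\subset\R$ be a locally finite set. A {\em spin} of $\xi$ is a right-continuous function $s:\R\to\{\pm1\}$ which jumps exactly at the points of $\xi$. It is unique up to a global sign. For even $k$ and distinct $x_1,\dots,x_k\in\xi$, put
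\begin{equation}\label{sigma}
\sigma(x):=\sgn\Delta(x)\prod_{j=1}^ks'(x_j),\qquad s'\text{ a spin of }\xi\setminus\{x_1,\dots,x_k\}.
\end{equation}
For random $\xi$, the correlation measure is $\E\sum_x\delta_x$ and the {\em signed correlation measure} is $\E\sum_x\sigma(x)\delta_x$. Both sums run over the $k$-tuples of distinct points of $\xi$.

In this section $k$ is even and $n$ is large, so that $n>k+1$ and $\|U\|<a$.

\begin{lemma}\label{lem:corner}
Let $O$ be a Haar orthogonal matrix of size $N$ and write
$$
OAO^T=\begin{pmatrix}A_0&A_1\\A_1^T&A'\end{pmatrix},\qquad A_0\text{ of size }k .
$$
There is a random matrix $B\in\cB_k$, with upper left corner $A_0$ and with density proportional to $\det(1-B^2/a^2)^{(n-k-1)/2}$ on $\{\|B\|<a\}$, such that the spectrum of $A'$ consists of $a$ and $-a$, each $n-k$ times, and of $-b_1,\dots,-b_{k+r}$. Moreover
\begin{equation}\label{traces}
\tr A_0^2+2\tr A_1A_1^T=2ka^2+\tr U^2-\tr B^2 .
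\end{equation}
\end{lemma}

\begin{proof}
Let $\mathcal I$ be the set of real symmetric matrices $T$ of size $2(n+r)$ with $T^2=a^2$ and $\tr T=0$. Suppose that $T=\left(\begin{smallmatrix}C&L^T\\L&C'\end{smallmatrix}\right)\in\mathcal I$, where $C$ has size $m$ and $\|C\|<a$. Then
$$
L^TL=a^2-C^2,\qquad C'L=-LC,\qquad C'^2=a^2-LL^T .
$$
So $L$ is injective, and on its range $C'$ is similar to $-C$. On the orthogonal complement of the range, $C'$ has square $a^2$ and trace zero. This has two consequences.
\begin{itemize}
\item[(a)] The spectrum of $C'$ consists of that of $-C$ and of $\pm a$, each $n+r-m$ times.
\item[(b)] Any two elements of $\mathcal I$ with the corner $C$ are conjugate by an orthogonal matrix of the form $1_m\oplus O$.
\end{itemize}

Under the invariant probability measure on $\mathcal I$, the matrix $(1+T/a)/2$ is a uniformly distributed projection of rank $n+r$. Its corner of size $m\leq n+r$ has the matrix beta distribution with both parameters equal to $(n+r)/2$; see \cite[Section 3.3]{Muir}. In other words, $C$ has density proportional to
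\begin{equation}\label{beta}
\det(1-C^2/a^2)^{(n+r-m-1)/2},\qquad\|C\|<a .
\end{equation}

For $C$ symmetric of size $r$ with $\|C\|<a$, put
$$
T_0(C):=\begin{pmatrix}C&\sqrt{a^2-C^2}\\ \sqrt{a^2-C^2}&-C\end{pmatrix}\oplus a1_n\oplus(-a)1_n,
$$
and let $T(C)$ be its conjugate by $1_r\oplus O$. By (b), the law of $T(C)$ is, for almost every $C$, the invariant measure conditioned on the $r$-corner being $C$. Hence the corner of size $m=r+k$ of $T(C)$ has the density (\ref{beta}), restricted to the matrices with that $r$-corner and normalized. Both laws depend continuously on $C$, so this holds for every $C$, and in particular for $C=U$.

The lower right $N\times N$ corner of $T_0(U)$ is $A$, up to the order of the diagonal entries. Let $B$ be the $(r+k)$-corner of $T(U)$, with its two groups of indices interchanged. It has the stated density, and (a) gives the spectrum of $A'$. Finally, both sides of (\ref{traces}) equal $\tr A^2-\tr A'^2$.
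\end{proof}

Given $B$, let $A'$ be any symmetric matrix with the spectrum just described. With $W$ a GOE matrix of size $N-k$, define
\begin{align*}
\zeta_B(x)&:=\ep^{k-1/2}a^{-2(n-k)}\det(\ep x-A'-\sqrt\ep\,W),\\
f_n(B)&:=\mathbf 1_{\|B\|<a}\det(1-B^2/a^2)^{(n-k-1)/2}\,e^{\tr B^2/4\ep},\\
g_n(Y)&:=\prod_{j=1}^k(1+y_j^2/a^2)^{n-k}e^{-y_j^2/2\ep}.
\end{align*}
With $Z_m:=\int_{\R^m}|\Delta(\lambda)|e^{-\ep\sum\lambda_i^2/4}d\lambda$, define also
\begin{equation}\label{Cn}
C_n:=\frac{N!\,Z_{N-k}}{(N-k)!\,Z_N}\cdot
\frac{e^{-ka^2/2\ep}\,\big(\ep^{1/2-N}a^{2(n-k)}\big)^k}{\int_{\cB_k}f_n(B)\,e^{-(\tr B^2-\tr U^2)/4\ep}\,dB}.
\end{equation}

\begin{proposition}\label{prop:finite}
The $k$-point correlation function of $M_n$ is
\begin{equation}\label{finite}
\rho^{(n)}_k(x)=C_n|\Delta(x)|\int_{\cB_k}f_n(B)\,e^{\sum_j(x_jB_{jj}/2-\ep x_j^2/4)}\;\E\prod_{j=1}^k|\zeta_B(x_j)|\;dB .
\end{equation}
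The density $\Psi_k^{(n)}$ of the signed correlation measure is given by the same formula without the absolute values. Furthermore
\begin{equation}\label{dual}
\E\prod_{j=1}^k\zeta_B(x_j)=\int_{\cY_k}g_n(Y)P(B,Y)\,e^{\sum_j(\ii x_jY_{jj}+\ep x_j^2/2)}\,dY .
\end{equation}
\end{proposition}

\begin{proof}
Let $C$ be symmetric of size $m$. By Weyl's integration formula, the eigenvalues of $\ep^{-1}C+\ep^{-1/2}W$, listed in random order, have the density
$$
p_m(\lambda;C)=Z_m^{-1}|\Delta(\lambda)|\;\E_O\exp\Big(-\frac1{4\ep}\tr(\ep\diag\lambda-OCO^T)^2\Big).
$$
Take $C=A$, split $\lambda=(x,\lambda')$ and put $X=\diag x$. Replacing $O$ by $(1_k\oplus O')O$ and averaging over $O'$ gives
\begin{multline*}
p_N(x,\lambda';A)=\frac{Z_{N-k}}{Z_N}|\Delta(x)|\prod_{i,j}|x_j-\lambda_i'|\\
\times\E_O\Big[e^{-\frac1{4\ep}(\tr(\ep X-A_0)^2+2\tr A_1A_1^T)}\,p_{N-k}(\lambda';A')\Big].
\end{multline*}
By (\ref{traces}) the exponent equals
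$$
\sum_j\big(\tfrac12x_jB_{jj}-\tfrac14\ep x_j^2\big)+\frac1{4\ep}\big(\tr B^2-\tr U^2-2ka^2\big).
$$
Insert the law of $B$, integrate over $\lambda'$ and multiply by $N!/(N-k)!$. This is (\ref{finite}). The sign (\ref{sigma}) is the sign of $\Delta(x)\prod_{i,j}(x_j-\lambda'_i)$, which proves the second statement.

The duality \cite[Proposition 1]{Des}, for $\beta=1$ and in our normalization, says the following. If $C$ is real symmetric with eigenvalues $c_l$, and $S=\diag(s_1,\dots,s_k)$, then
$$
\E\prod_{j=1}^k\det(s_j-C-\sqrt\ep\,W)=\int_{\cY_k}\prod_l\Qdet(S+\ii\sqrt\ep\,Y-c_l)\,e^{-\frac12\tr Y^2}dY .
$$
Apply it with $C=A'$ and $S=\ep X$, and substitute $Y\mapsto(\ii\ep X-Y)/\sqrt\ep$. The complex shift is allowed because the integrand is a polynomial times a Gaussian. The right-hand side becomes
$$
\ep^{-k(2k-1)/2}\int_{\cY_k}P(B,Y)\prod_j(-a^2-y_j^2)^{n-k}\;e^{-\tr Y^2/2\ep+\sum_j(\ii x_jY_{jj}+\ep x_j^2/2)}\,dY .
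$$
Since $k$ is even, this is (\ref{dual}).
\end{proof}

\section{The scaling limit of the signed correlation functions}

\begin{proposition}\label{prop:limit}
The eigenvalue processes of the $M_n$ are tight. Every subsequential limit $\xi$ is simple, and the number of its points in a bounded set has all moments. The correlation measures converge vaguely, along the subsequence, to those of $\xi$. For even $k$, the signed correlation measure of $\xi$ is $\Psi_k(x)dx$.
\end{proposition}

\begin{proof}
Since $a^4=2n$ and $\ep^{-1}=a^2+\tau_n$, expansion of the logarithms gives
$$
f_n(B)\to e^{-\frac12\tr V(B)},\qquad g_n(Y)\to e^{-\tr V(\ii Y)},
$$
locally uniformly. We have $\log(1-t)\leq-t-t^2/2$ for $0\leq t<1$, and $\log(1+t)\leq t-t^2/(2+2t)$ for $t\geq0$. Hence, for large $n$,
\begin{align}
f_n(B)&\leq e^{\tr(CB^2-B^4/16)},\label{fbound}\\
g_n(Y)&\leq\prod_j\exp\Big(\frac{|\tau_n|y_j^2}2-\frac{y_j^4}{4(1+y_j^2/a^2)}\Big)\leq Ce^{-\tr Y^2}.\notag
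\end{align}
Here and below $C$ and $c$ denote positive constants. The Appendix shows that
\begin{equation}\label{Climit}
C_n\to(8\pi e^{\tau^2/2})^{-k/2}e^{\frac12\tr V(U)} .
\end{equation}
By Proposition \ref{prop:finite} and dominated convergence, $\Psi_k^{(n)}\to\Psi_k$ locally uniformly.

For even $k$ we also have $\prod_j|\zeta_B(x_j)|\leq\frac1k\sum_j\zeta_B(x_j)^k$, and (\ref{dual}) computes the expectation of each term on the right. So the same estimates bound $\rho_k^{(n)}$ on compact sets, uniformly in $n$. All moments of the number of eigenvalues in a bounded interval are therefore bounded in $n$. This gives tightness, and also the uniform integrability needed for the convergence of the correlation measures. The second correlation measure of $\xi$ is absolutely continuous, so $\xi$ is simple.

Finally, let $f$ be continuous with compact support away from the diagonals. The functional $\sum_x\sigma(x)f(x)$ is continuous at simple configurations, because $\sigma(x)$ depends only on the order of the points in a bounded interval. Its expectations converge by uniform integrability.
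\end{proof}

Until the end of Section \ref{sec:formula}, $\xi$ denotes such a subsequential limit and $s$ is its spin with $s(0)=1$. The jump of $s$ at $x\in\xi$ is $2s(x)$. For $k$ even and points $x_1<\dots<x_k$ of $\xi$, one has $\sigma(x)=(-1)^{k/2}\prod_js(x_j)$. Therefore, for $t_0\leq t_1\leq\dots\leq t_k$,
\begin{equation}\label{incr}
\E\prod_{j=1}^k\big(s(t_j)-s(t_{j-1})\big)=(-4)^{k/2}\int_{t_0}^{t_1}dx_1\cdots\int_{t_{k-1}}^{t_k}dx_k\;\Psi_k(x).
\end{equation}

\section{Saddle point asymptotics}

We need the behavior of $\Psi_k$ far out in two directions, one real and one complex. Put
$$
Q(d,d'):=d^2+dd'+d'^2,\qquad S_x(z):=xz-V(z).
$$
Let $\cL$ be either $\cY_k$ or the linear space parallel to $\cB_k$. Fix $|\theta|<\pi/8$ and non-zero reals $d_1,\dots,d_k$. Let $D$ be the diagonal matrix with these entries, completed in the second case by $d_{k+1}=\dots=d_{k+r}=0$.

\begin{lemma}\label{lem:saddle}
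Let $G_*=\Lambda e^{\ii\theta}D+O(1)$ be a complex diagonal matrix, where $\Lambda\to\infty$. Let $T_\Lambda(G)$ be the sum of the terms of degree at least two in $G$ in the polynomial
$$
\tr\big(\tfrac14X^4\pm\tfrac\tau2X^2\big),\qquad X=G_*+e^{\ii\theta}G/\Lambda .
$$
Then, for $G\in\cL$,
$$
T_\Lambda(G)\to\tfrac12e^{4\ii\theta}\sum_{i,j}Q(d_i,d_j)|G_{ij}|^2,
$$
and $\re T_\Lambda(G)\geq c\|G\|^2$ on $\cL$ for all large $\Lambda$.
\end{lemma}

\begin{proof}
Let $h(G)=\frac14\tr\big((D+G)^4-D^4-4D^3G\big)$. This function is convex and grows like $\|G\|^4$. Its lowest order part is $\frac12\sum Q(d_i,d_j)|G_{ij}|^2$, which is positive definite on $\cL$. Hence $h(G)\geq c(\|G\|^2+\|G\|^4)$ on $\cL$. Now
$$
T_\Lambda(G)=e^{4\ii\theta}\Lambda^4h(G/\Lambda^2)+O\big(\Lambda^{-1}\|G\|^2+\Lambda^{-3}\|G\|^3\big).
$$
The error is $O(\Lambda^{-1})(\|G\|^2+\Lambda^{-4}\|G\|^4)$, and $\cos4\theta>0$. Both claims follow.
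\end{proof}

In (\ref{Psi}), either domain of integration may be replaced by $G_*+e^{\ii\theta}\cL$, provided $G_*$ has the corner $U$ in the case of $\cB_k$. Indeed, the integral over $G_*+\mu\cL$ is holomorphic in the free entries of $G_*$ and in $\mu$, for $|\arg\mu|<\pi/8$, and it is constant for real values of these parameters. We always take $G_*$ to be a critical point of the exponent. Lemma \ref{lem:saddle} then allows us to use dominated convergence in $G$. With our normalizations, the limiting Gaussian integrals are
\begin{equation}\label{gauss}
\begin{aligned}
\int e^{-\frac14\sum q_{ij}G_{ij}^2}\,dG&=\prod_{i\leq k,\ i\leq j\leq k+r}q_{ij}^{-1/2}&&\text{for }B,\\
\int e^{-\frac12\sum q_{ij}|G_{ij}|^2}\,dG&=\prod_iq_{ii}^{-1/2}\prod_{i<j}q_{ij}^{-2}&&\text{for }Y.
\end{aligned}
\end{equation}

For large negative $x$, the equation $V'(\cdot)=x$ has a real root $b$ and two roots $z,\bar z=-b/2\pm\ii v$. Here $v=v(x)>0$ satisfies $4v^2=3b^2-4\tau$ and tends to infinity. Write $\sinc t=\sin t/t$.

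\begin{proposition}\label{prop:sine}
As $x\to-\infty$, locally uniformly in $(p,p')\in\R^2$,
$$
\frac1{v^2}\,\Psi_2\Big(x+\frac pv,\;x+\frac{p'}v\Big)\to-\frac1{2\pi}\sinc'(p'-p).
$$
\end{proposition}

\begin{proof}
On $\cY_2$, the measure $dY$ is the product of $(24\pi)^{-1}(y_1-y_2)^4dy_1dy_2$ and the uniform probability measure on the four-sphere of directions of the traceless part of $Y$. The average of $e^{\ii(x_1Y_{11}+x_2Y_{22})}$ over this sphere is
\begin{equation}\label{angular}
e^{\frac\ii2(x_1+x_2)(y_1+y_2)}\;\phi\big(\tfrac12(x_2-x_1)(y_1-y_2)\big),
\end{equation}
where
$$
\phi(t):=\frac34\int_{-1}^1(1-\omega^2)e^{\ii t\omega}d\omega=-\frac{3\sinc't}{t}.
$$

Move the contours to $\ii y_j=-b/2+\ii\eta_j$, $\eta_j\in\R$. The function $\re S_x(-b/2+\ii\eta)$ is an even quartic in $\eta$ with critical points $\pm v$, so it equals
$$
\re S_x(z)-\tfrac14(\eta^2-v^2)^2 .
$$
On each half-line put $\eta_j=\pm(v+\gamma_j/v)$. Then $(\eta_j^2-v^2)^2\geq\gamma_j^2$, which gives Gaussian domination in $\gamma_j$. For $B$, use Lemma \ref{lem:saddle} with $\theta=0$, $\Lambda=|b|$ and $G_*=\diag(b,b,u_1,\dots,u_r)$.

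The two quadrants with $\eta_1\eta_2>0$ are negligible, because $(y_1-y_2)^4=(\gamma_1-\gamma_2)^4v^{-4}$ there. In each of the other two quadrants, the leading contributions are as follows.
\begin{itemize}
\item The Gaussian integral in $B$ gives $(2v)^{-3}|b|^{-2r}e^{S_x(b)}$, by (\ref{gauss}) and $3b^2\sim4v^2$.
\item The coupling $P$ gives $|b-z|^4|z|^{2r}\sim(2v)^4|b|^{2r}$.
\item The Jacobian and the angular factor give $(24\pi)^{-1}(2v)^4\phi(p'-p)$.
\item The Gaussian integrals in $\eta_1$ and $\eta_2$ are complex conjugates. Their product is $2\pi|V''(z)|^{-1}e^{S_x(z)+S_x(\bar z)}$, and $|V''(z)|\sim(2v)^2$.
\item The remaining dependence on $p,p'$ is $\exp\big((p+p')(b+z+\bar z)/2v\big)=1$.
\end{itemize}
The first, second and fourth power sums of $b,z,\bar z$ are $0$, $2\tau$ and $2\tau^2$. Thus $S_x(b)+S_x(z)+S_x(\bar z)=\tau^2/2$, which cancels the factor $e^{-\tau^2/2}$ in (\ref{Psi}). With $t=p'-p$ we obtain
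$$
\Psi_2=\frac1{8\pi}\cdot\frac tv\cdot2\cdot\frac{2\pi(2v)^3}{24\pi}\,\big(\phi(t)+o(1)\big)=v^2\Big(\frac{t\phi(t)}{6\pi}+o(1)\Big),
$$
as claimed.
\end{proof}

\begin{proposition}\label{prop:complex}
Let $d_1,\dots,d_k>0$ and $x_j=e^{\ii\pi/4}(\Lambda d_j)^3$. There are non-zero numbers $c_k(\Lambda)$, independent of the $d_j$, and $h_\Lambda(d)$, independent of $k$, such that
\begin{equation}\label{complex}
\lim_{\Lambda\to\infty}\frac{\Psi_k(x)}{c_k(\Lambda)\prod_jh_\Lambda(d_j)}=\prod_{i<j}\frac{d_j-d_i}{\sqrt{Q(d_i,d_j)}} .
\end{equation}
\end{proposition}

\begin{proof}
Let $\kappa=e^{-2\pi\ii/3}$. The equation $V'(\cdot)=x_j$ has roots
$$
b_j^*=\Lambda e^{\ii\pi/12}d_j+O(\Lambda^{-1}),\qquad \ii y_j^*=\kappa\Lambda e^{\ii\pi/12}d_j+O(\Lambda^{-1}).
$$
The second relation says that $y_j^*=-\Lambda e^{-\ii\pi/12}d_j+O(\Lambda^{-1})$. Apply Lemma \ref{lem:saddle} to $B$ with $\theta=\pi/12$ and $G_*=\diag(b^*_1,\dots,b^*_k,u_1,\dots,u_r)$. Apply it to $Y$ with $\theta=-\pi/12$, with $-d_j$ in place of $d_j$, and with $G_*=\diag(y^*_1,\dots,y_k^*)$.

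We absorb into $c_k$ the constants and the powers of $\Lambda$, and into $h_\Lambda$ the factors that involve a single $d_j$. The latter are $\exp(\frac12S_{x_j}(b_j^*)+S_{x_j}(\ii y_j^*))$ and a power of $d_j$ which does not depend on $k$. None of these factors vanishes.

It remains to collect the factors attached to a pair $i<j$. Write $Q=Q(d_i,d_j)$. The Vandermonde determinant gives $d_j^3-d_i^3=(d_j-d_i)Q$. The Gaussian integrals (\ref{gauss}) give $Q^{-1/2}$ and $Q^{-2}$. The coupling $P$ gives $(d_i-\kappa d_j)(d_j-\kappa d_i)=-\kappa Q$. The product is a constant times $(d_j-d_i)Q^{-1/2}$.
\end{proof}

\section{Integration from $-\infty$}

Write $x=(w,x')$ with $x'\in\C^{k-1}$, and put $p:=B_{11}/2$ and $\omega:=p+\ii Y_{11}$. The variable $w$ enters (\ref{Psi}) only through the factor $\Delta(w,x')e^{w\omega}$. Define a contour $\Gamma_p$ as follows. For $p\geq0$ it is the line $\R-2\ii$. For $p<0$ it is the sum of the line $\R+2\ii$ and the positively oriented circle of radius $2$ about $\ii p$.

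\begin{proposition}\label{prop:abel}
For real $w$ and for $x'$ in a compact subset of $\C^{k-1}$,
\begin{equation}\label{growth}
|\Psi_k(w,x')|\leq Ce^{C|w|^{2/3}} .
\end{equation}
The limit $\lim_{\eta\downarrow0}\int_{-\infty}^0e^{\eta w}\Psi_k(w,x')dw$ exists locally uniformly on $\C^{k-1}$. It equals the absolutely convergent integral obtained from (\ref{Psi}) by letting $Y_{11}$ run along $\Gamma_p$ and replacing $\Delta(w,x')e^{w\omega}$ by
\begin{equation}\label{primitive}
\sum_{m=0}^{k-1}\frac{(-1)^m\,(\partial_w^m\Delta)(0,x')}{\omega^{m+1}} .
\end{equation}
\end{proposition}

\begin{proof}
Put $\beta=(\tr B^4)^{1/4}$ and $t=(\tr Y^4)^{1/4}$, so that $|B_{11}|\leq\beta$ and $Y_{11}^2\leq(Y^2)_{11}\leq t^2$. With $e_{11}$ the matrix unit and $q$ real,
\begin{equation}\label{shift}
\re\tr(Y+\ii qe_{11})^4=t^4-q^2\big(4(Y^2)_{11}+2Y_{11}^2\big)+q^4 .
\end{equation}
Shift the contour of $Y_{11}$ by $\ii q$, where $w=8q^3$. The logarithm of the modulus of the integrand in (\ref{Psi}) is then at most
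$$
-\tfrac18\beta^4+4|q|^3\beta-\tfrac14(t^4-6q^2t^2+q^4)-8q^4+C(1+\beta^2+t^2+q^2).
$$
Since $4|q|\beta\leq\beta^2+4q^2$, this is at most
\begin{multline*}
-\tfrac18(\beta^2-4q^2)^2-\tfrac14(t^2-3q^2)^2+C(1+\beta^2+t^2+q^2)\\
\leq-\beta^2-t^2+C'(1+q^2).
\end{multline*}
This proves (\ref{growth}). The bound remains true if we integrate over $Y_{11}$, take the absolute value, and then integrate over the other coordinates. For $0<\eta\leq1$, Fubini's theorem therefore lets us integrate over $w$ with those other coordinates fixed.

To do so, move $Y_{11}$ to a horizontal line below $\ii(p+\eta)$. There $\re(\omega+\eta)>0$, so the $w$-integral converges absolutely and gives (\ref{primitive}) with $\omega+\eta$ in place of $\omega$. The only pole is at $Y_{11}=\ii(p+\eta)$, so the line can be deformed into $\Gamma_p$. On $\Gamma_p$ we have $|\omega+\eta|\geq1$ for $0\leq\eta\leq1$.

It remains to dominate the rest of the integrand. On the two lines the shift is bounded, and the quartic decay is unchanged. On the circle, use (\ref{shift}) with $|Y_{11}|\leq2$ and $|q-p|\leq2$. Up to $O(1+\beta^3+t^3)$, the logarithm of the modulus is at most
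$$
-\tfrac18\beta^4-\tfrac14(t^4-4p^2t^2+p^4)\leq-\tfrac18\beta^4-\tfrac18t^4+\tfrac74p^4\leq-\tfrac1{64}\beta^4-\tfrac18t^4,
$$
because $|p|\leq\beta/2$. Dominated convergence as $\eta\downarrow0$ finishes the proof.
\end{proof}

Let $\Phi_R$ be the entire function defined by (\ref{Phi}) with $-R$ in place of $-\infty$. Since $\Psi$ is antisymmetric in the $w_l$, the value of $\Phi_R$ does not change if every lower limit is replaced by $-R$. Interchanging two pairs $(w_l,x_l)$ is an even permutation, so $\Phi_R$ is symmetric in $x_1,\dots,x_p$. By Proposition \ref{prop:abel},
\begin{equation}\label{PhiAbel}
\Phi=\lim_{\eta\downarrow0}\int_0^\infty\eta e^{-\eta R}\,\Phi_R\,dR
\end{equation}
locally uniformly. Hence {\em $\Phi$ is entire, and it is symmetric in the variables before the semicolon.}

\section{A formula for the correlation functions}\label{sec:formula}

This section proves Theorem \ref{thm:formula}. Two more ingredients are needed. The first is that the spin has mean zero at $-\infty$.

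\begin{proposition}\label{prop:mean}
As $\eta\downarrow0$, $\ \bar s_\eta:=\int_0^\infty\eta e^{-\eta R}s(-R)\,dR\to0$ in $L^1$.
\end{proposition}

\begin{proof}
Put $\Sigma_x(p,p'):=\E\,s(x+p/v)s(x+p'/v)$, with $v=v(x)$, and $\Si(t):=\int_0^t\sinc$. Let $0\leq p\leq p'$. By (\ref{incr}) with $k=2$ and Proposition \ref{prop:sine},
$$
\Sigma_x(p,p')-1-\Sigma_x(0,p')+\Sigma_x(0,p)\to\frac2\pi\big(\Si(p')-\Si(p'-p)-\Si(p)\big)
$$
as $x\to-\infty$, locally uniformly. That is,
\begin{equation}\label{cocycle}
\Sigma_x(p,p')=\Sigma(p'-p)+\chi_x(p')-\chi_x(p)+o(1),
\end{equation}
where
$$
\Sigma(t):=1-\frac2\pi\Si(|t|),\qquad\chi_x(p):=\Sigma_x(0,p)+\frac2\pi\Si(p).
$$
We have $|\chi_x|\leq3$. We also have $\Sigma(t)\to0$ as $|t|\to\infty$; this is where the value of the constant in Proposition \ref{prop:sine} is used.

Fix $L>\ell>0$ and let $m_x(p):=\ell^{-1}\int_0^\ell s(x+(p+q)/v)\,dq$. Under an average over $p\in[0,L]$, the terms $\chi_x$ in (\ref{cocycle}) cancel up to boundary terms. So
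$$
\limsup_{x\to-\infty}\frac1L\int_0^L\E\,m_x(p)^2\,dp\leq\frac1{\ell^2}\int_0^\ell\!\!\int_0^\ell\Sigma(q'-q)\,dq\,dq'+\frac{6\ell}L .
$$
The mean of $s$ over $[x,x+L/v]$ differs from $L^{-1}\int_0^Lm_x$ by at most $2\ell/L$. Given $\delta>0$, choose first $\ell$, then $L$, then $R_0$ large. By the Cauchy--Schwarz inequality, the mean of $s$ over $[x,x+L/v(x)]$ then has $L^1$ norm at most $\delta$ for every $x\leq-R_0$.

Lay such intervals end to end, starting at $-R$, until $-R_0$ is passed. They cover $[-R,0]$ up to a set of bounded length. As $\delta$ is arbitrary, $R^{-1}\int_{-R}^0s\to0$ in $L^1$. Finally, integration by parts gives
$$
\bar s_\eta=\int_0^\infty\eta^2Re^{-\eta R}\Big(\frac1R\int_{-R}^0s\Big)dR,
$$
and the proposition follows.
\end{proof}

The second ingredient expresses a product of spins through increments. For $J=\{j_1<\dots<j_p\}\subset[k]$, with $j_0:=0$, put
$$
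\pi_J(s_0,\dots,s_k):=\prod_{l=1}^p(-1)^{j_l-l}\,(s_{j_l}-s_{j_{l-1}}),\qquad\pi_\emptyset:=1 .
$$

\begin{lemma}\label{lem:comb}
There is a function $g$ on $\{\pm1\}^k$ such that, for $s_0\in\R$ and $s_1,\dots,s_k\in\{\pm1\}$,
$$
\sum_{k-|J|\ {\rm even}}\pi_J=s_1\cdots s_k+s_0\,g(s_1,\dots,s_k).
$$
\end{lemma}

\begin{proof}
The sum is affine in $s_0$, so we may take $s_0=0$. Let $\mathsf e_k$ and $\mathsf o_k$ be the sums of $\pi_J$ over the $J\subset[k]$ with $k-|J|$ even and odd respectively. Let $\mathsf e_k'$ and $\mathsf o_k'$ be the corresponding sums of $\pi_Js_{\max J}$, where $\max\emptyset:=0$. For $J\subset[k-1]$ we have $\pi_{J\cup\{k\}}=(-1)^{k-1-|J|}\pi_J\,(s_k-s_{\max J})$. Hence
\begin{align*}
\mathsf e_k&=\mathsf o_{k-1}+s_k\mathsf e_{k-1}-\mathsf e'_{k-1},&
\mathsf e_k'&=\mathsf o'_{k-1}+\mathsf e_{k-1}-s_k\mathsf e'_{k-1},\\
\mathsf o_k&=\mathsf e_{k-1}-s_k\mathsf o_{k-1}+\mathsf o'_{k-1},&
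\mathsf o_k'&=\mathsf e'_{k-1}-\mathsf o_{k-1}+s_k\mathsf o'_{k-1}.
\end{align*}
The initial values are $\mathsf e_0=1$ and $\mathsf o_0=\mathsf e_0'=\mathsf o_0'=0$. By induction $\mathsf o'_k=0$ and $\mathsf e_k'=\mathsf o_k$. Therefore $\mathsf e_k=s_k\mathsf e_{k-1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:formula}]
{\em Step 1: The correlation functions of $\xi$.} Let $k\geq1$. Let $f$ be continuous with compact support in $\{-L<x_1<\dots<x_k\}$, and let $R>L>0$. Fix a tuple $x$ of points of $\xi$ in this support, and put $x_0:=-R$. Let $s'$ be the spin of $\xi':=\xi\setminus\{x_1,\dots,x_k\}$ which agrees with $s$ to the left of $-L$, and put $s_j:=s'(x_j)$ for $0\leq j\leq k$.

Take $J=\{j_1<\dots<j_p\}$ with $k-p$ even, and points $w_l\in\xi'\cap(x_{j_{l-1}},x_{j_l})$. We compute the sign (\ref{sigma}) of
$$
z=(w_1,x_{j_1},\dots,w_p,x_{j_p},x_{[k]\setminus J}).
$$
This tuple is an even permutation of the one obtained from $x$ by inserting each $w_l$ just before $x_{j_l}$. Moving the $w_l$ from there to the front gives
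$$
\sgn\Delta(z)=(-1)^{\sum_l(j_l-1)}\prod_{i,l}\sgn(x_i-w_l).
$$
With the convention $\sgn0=1$, the function $s'(t)\prod_l\sgn(t-w_l)$ is a spin of $\xi'\setminus\{w_1,\dots,w_p\}$. Its product over the entries of $z$ is
$$
s_1\cdots s_k\prod_{i,l}\sgn(x_i-w_l)\cdot(-1)^{p(p-1)/2}\prod_ls'(w_l).
$$
Hence
$$
\sigma(z)=s_1\cdots s_k\prod_{l=1}^p(-1)^{j_l-l}s'(w_l).
$$
The sum of $2s'(w_l)$ over the possible $w_l$ telescopes to $s_{j_l}-s_{j_{l-1}}$. By Proposition \ref{prop:limit},
$$
\int f(x)\,\Phi_R(x_J;x_{[k]\setminus J})\,dx=\E\sum_xf(x)\,s_1\cdots s_k\,\pi_J(s_0,\dots,s_k).
$$
Sum over $J$ and use Lemma \ref{lem:comb}. As $s_0=s(-R)$, we get
$$
\int f(x)\sum_J\Phi_R(x_J;x_{[k]\setminus J})\,dx=\E\sum_xf(x)+\E\big[s(-R)\,\Xi\big],
$$
where the random variable $\Xi$ is integrable and does not depend on $R$.

Now integrate against $\eta e^{-\eta R}dR$ and let $\eta\downarrow0$. The range $R\leq L$ contributes $O(\eta)$. The last term tends to zero by Proposition \ref{prop:mean}, since $|\bar s_\eta|\leq1$. By (\ref{PhiAbel}), the correlation measure of $\xi$ has the density (\ref{rho}) on $\{x_1<\dots<x_k\}$. It does not charge the diagonals, because $\xi$ is simple.

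{\em Step 2: The limit is unique.} Let $k$ be even and $-R<t_1<\dots<t_k$. Apply Lemma \ref{lem:comb} with $s_0=s(-R)$ and $s_j=s(t_j)$. Only sets $J$ of even size occur, so (\ref{incr}) expresses each $\E\pi_J$ through $\Psi_{|J|}$. Averaging over $R$ as in Step 1 removes the term $s_0g$. Thus $\E\prod_js(t_j)$ is the same for all subsequential limits.

These moments determine the joint law of the parities of the numbers of points in half-open intervals. For a simple process, the number of points in an interval is the limit of the number of odd cells in its dyadic partitions. So all subsequential limits have the same law. Together with Proposition \ref{prop:limit}, this gives the convergence statements.
\end{proof}

\section{Examples}\label{sec:examples}

\subsection{One and two points}

Formula (\ref{rho}) reads
\begin{align*}
\rho_1(x)&=2\int_{-\infty}^x\Psi_2(w,x)\,dw,\\
\rho_2(x_1,x_2)&=\Psi_2(x_1,x_2)+4\int_{-\infty}^{x_1}dw_1\int_{x_1}^{x_2}dw_2\;\Psi_4(w_1,x_1,w_2,x_2),\qquad x_1<x_2 .
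\end{align*}
Let $r=0$. The eigenvalues of $B\in\cB_2$ carry the measure $(8\sqrt{2\pi})^{-1}|b_1-b_2|db_1db_2$, and the angular average is a Bessel function $I_0$. Together with (\ref{angular}), this gives
\begin{multline*}
\Psi_2\Big(x-\frac\delta2,\,x+\frac\delta2\Big)=\frac{e^{-\tau^2/2}\,\delta}{1536\,\pi^2\sqrt{2\pi}}\int_{\R^4}
I_0\Big(\frac{\delta(b_1-b_2)}4\Big)\,\phi\Big(\frac{\delta(y_1-y_2)}2\Big)\\
\times|b_1-b_2|\,(y_1-y_2)^4\prod_{l,j=1}^2(b_l-\ii y_j)\prod_{j=1}^2e^{\frac12S_x(b_j)+S_x(\ii y_j)}\,db_j\,dy_j .
\end{multline*}

\subsection{Cusps of Wigner-type matrices}

We recall the main theorem of \cite{CEKS}. Let $H$ be a real symmetric $N\times N$ matrix with independent entries and bounded diagonal mean. Assume that the variances are at least $c/N$, that the centered entries of $\sqrt NH$ have bounded moments, and that the solution of the Dyson equation is bounded near a point $\mathfrak b$. Assume that the self-consistent density has at $\mathfrak b$ an exact cusp, or a gap of length $g=O(N^{-3/4})$ centered at $\mathfrak b$, or a local minimum of height $\varrho=O(N^{-1/4})$. The slope $\gamma$ is normalized so that the density is asymptotic to $\frac{\sqrt3}{2\pi}\gamma^{4/3}|\lambda-\mathfrak b|^{1/3}$ for $N^{-3/4}\ll|\lambda-\mathfrak b|\ll1$. In the three cases put
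$$
\alpha=0,\qquad\alpha=3(\gamma g/4)^{2/3}N^{1/2},\qquad\alpha=-(\pi\varrho/\gamma)^2N^{1/2}.
$$
Then the $k$-point function of the rescaled eigenvalues $\gamma N^{3/4}(\lambda_i-\mathfrak b)$ differs by $o(1)$, against test functions in $C^1_c$, from a distribution $p^{\rm GOE}_{k,\alpha}$ that does not depend on the ensemble. The same limit appears for correlated entries \cite{EHR}.

\begin{proof}[Proof of Corollary \ref{cor:univ}]
Take $r=0$, so that $N=a^4$, and put
$$
H:=\frac\ep aM_n=\diag(1_n,-1_n)+\sqrt{t/N}\;W,\qquad t=(1+\tau_n/a^2)^{-1}.
$$
The Dyson equation for $H$ reduces to $\lambda=\omega-t\omega/(1-\omega^2)$. Its solution has the components $(\pm1-\omega)^{-1}$, which are bounded near $\lambda=0$, and the density is $|{\rm Im}\,\omega|/\pi t$. With $\omega=-z/a$ and $\lambda=x/a^3$, the equation becomes $x=z^3-\tau_nz+O(a^{-2})$.

So $\mathfrak b=0$ and $\gamma=1+o(1)$. For $\tau_n>0$ there is a gap with $g\sim4(\tau_n/3)^{3/2}a^{-3}$, and for $\tau_n<0$ there is a minimum with $\varrho\sim\sqrt{-\tau_n}/\pi a$. In all cases the cusp parameter is $\tau_n+o(1)$. Given $\alpha$, we can therefore choose $\tau_n\to\alpha$ so that the parameter equals $\alpha$. Since $M_n=(1+o(1))\gamma N^{3/4}H$, Theorem \ref{thm:formula} identifies $p^{\rm GOE}_{k,\alpha}$ with (\ref{rho}). The last assertion is Theorem \ref{thm:nonpf}, proved below.
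\end{proof}

\section{The real Pearcey process is not Pfaffian}

Let $F(x_1,\dots,x_k)$ be the entire function on the right of (\ref{rho}). It agrees with $\rho_k$ for increasing real arguments, but it is not symmetric. Its failure to be symmetric determines $\Psi$.

\begin{lemma}\label{lem:extract}
If $|I|$ is odd, then for all complex $t$ and $x_I$,
$$
\sum_{T\subset I}(-1)^{|T|}F(x_T,t,x_{I\setminus T})=2^{(|I|+1)/2}\,\Psi_{|I|+1}(t,x_I).
$$
\end{lemma}

\begin{proof}
Expand each $F$ by (\ref{rho}), and group the terms according to the set of variables placed before the semicolon. Suppose that this set contains some $x_i$. Moving $i$ into or out of $T$ reverses the sign $(-1)^{|T|}$. It does not change $\Phi$, which is symmetric in the first group of variables, while the second group keeps its order. So these terms cancel.

The first group has even size, so it cannot consist of $t$ alone. Only the empty group remains, and its contribution is
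$$
\sum_T(-1)^{|T|}\Psi_{|I|+1}(x_T,t,x_{I\setminus T})=\sum_T\Psi_{|I|+1}(t,x_T,x_{I\setminus T}).
$$
Divide $I$ into consecutive pairs and one last element. If $T$ splits some pair, exchange the two elements of the first such pair. This is an involution which reverses the sign of the term. There are $2^{(|I|+1)/2}$ sets $T$ that split no pair, and for each of them $(x_T,x_{I\setminus T})$ is an even permutation of $x_I$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:nonpf}]
Suppose that the process is of kernel type on $E$, with functions $K_1,\dots,K_\nu$. Fix $m\geq1$ and put $L:=(\nu(4m+1)+1)^\nu$.

{\em Step 1: An upper bound for a rank.} For points
$$
x_1<\dots<x_m<t_1<\dots<t_{L+1}<x_1'<\dots<x_m'
$$
of $E$, consider the matrix with entries $F(x_T,t_l,x'_{T'})$. Its rows are indexed by the pairs $T,T'\subset[m]$ and its columns by $l$. For almost every choice of the points, all entries are given by the assumed formulas for the correlation functions.

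In those formulas, the variable $t=t_l$ enters through a product of at most $\nu$ of the $\nu(4m+1)$ functions
$$
K_j(t,t),\quad K_j(t,x_i),\quad K_j(x_i,t),\quad K_j(t,x_i'),\quad K_j(x_i',t).
$$
There are at most $L$ such products. Each row is a linear combination of them, with coefficients that do not depend on $l$. So the matrix has rank at most $L$.

Its minors of size $L+1$ are entire functions that vanish almost everywhere on an open set of real points. They therefore vanish identically. Put $x'=x$ and combine rows as in Lemma \ref{lem:extract}. We conclude that for every $x\in\C^m$ and every finite family of complex numbers $t_l$,
\begin{equation}\label{rank}
\operatorname{rank}\,\big[\Psi_{|I|+1}(t_l,x_I)\big]_{I,\,l}\leq L,
\end{equation}
where $I$ runs over the $2^{m-1}$ subsets of $[m]$ of odd size.

{\em Step 2: A lower bound for the same rank.} Fix $0<d_1<\dots<d_m$ and consider the functions
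$$
\psi_I(e):=\prod_{i\in I}\frac{d_i-e}{\sqrt{d_i^2+d_ie+e^2}},\qquad e>0 .
$$
They continue analytically along any path that avoids the $2m$ distinct points $\kappa^{\pm1}d_i$, where $\kappa$ is a primitive cube root of unity. A simple loop about $\kappa d_i$ changes the sign of $\psi_I$ exactly when $i\in I$. Different sets $I$ thus give different characters of the monodromy, so the $\psi_I$ are linearly independent. Choose $2^{m-1}$ positive numbers $e_l$ such that the square matrix $[\psi_I(e_l)]$, with $|I|$ odd, is invertible.

Now take $x_i=\exp(\ii\pi/4)(\Lambda d_i)^3$ and $t_l=\exp(\ii\pi/4)(\Lambda e_l)^3$. By Proposition \ref{prop:complex}, after its rows and columns are multiplied by non-zero numbers, the matrix in (\ref{rank}) converges to $[\psi_I(e_l)]$ as $\Lambda\to\infty$. It is therefore invertible for large $\Lambda$. We obtain
$$
2^{m-1}\leq(\nu(4m+1)+1)^\nu\qquad\text{for all }m,
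$$
which fails for large $m$.
\end{proof}

\noindent{\it Remark}: The obstruction is tied to the cube root at the cusp. We have $Q(d,d')=(d-\kappa d')(d-\bar\kappa d')$. If $\kappa$ is replaced by $-1$, which corresponds to a square root singularity, then $Q$ becomes a perfect square. The right-hand side of (\ref{complex}) then turns into Schur's Pfaffian $\prod_{i<j}(d_j-d_i)/(d_j+d_i)$.

\section{Appendix: evaluation of the normalizing constant}

We prove (\ref{Climit}). Mehta's integral \cite[Chapter 17]{Mehta} reads
$$
Z_j=(2/\ep)^{j(j+1)/4}(2\pi)^{j/2}\prod_{i=1}^j\frac{\Gamma(1+i/2)}{\Gamma(3/2)} .
$$
For $j=2n+O(1)$, Stirling's formula gives
$$
\frac{jZ_{j-1}}{Z_j}=\frac{(\ep/2)^{j/2}}{\sqrt2\,\Gamma(j/2)}\sim\frac{a^2e^n}{\sqrt{8\pi}}\Big(\frac\ep{a^4}\Big)^{j/2}.
$$
The first factor in (\ref{Cn}) is the product of these quantities over $N-k<j\leq N$. The sum of these $j$ is $kN-k(k-1)/2$.

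The functions $f_n$ are uniformly bounded, by (\ref{fbound}), and converge locally uniformly. The Gaussian in the denominator of (\ref{Cn}) concentrates at $B=0\oplus U$, and $\dim\cB_k=k(k+1)/2+kr$. So this denominator is asymptotic to
$$
a^{-k(k+1)/2-kr}\,e^{-\frac12\tr V(U)} .
$$

Now write $\ep=a^{-2}(1+\tau_n/a^2)^{-1}$ and $e^{-ka^2/2\ep}=e^{-kn-k\tau_na^2/2}$. The total power of $a$ in $C_n$ is
$$
2k-3\Big(kN-\frac{k(k-1)}2\Big)+k(2N-1)+2k(n-k)+\frac{k(k+1)}2+kr=0,
$$
because $N=2n+r$. What is left is
$$
C_n\sim(8\pi)^{-k/2}\,e^{\frac12\tr V(U)}\,e^{-k\tau_na^2/2}\,\Big(1+\frac{\tau_n}{a^2}\Big)^{kn+O(1)} .
$$
Since $n=a^4/2$, the product of the last two factors tends to $e^{-k\tau^2/4}$. This proves (\ref{Climit}).

\end{document}
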